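\documentclass[11pt]{article}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calQ}{\mathcal Q}

\title{A high-dimensional $1$-factorization theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph of even order $n$ and minimum degree $n/2$ has a perfect matching, and if it is large and regular then it splits entirely into perfect matchings. We prove an asymptotically sharp analogue of the second statement in every dimension. Let $n$ be large and satisfy the divisibility conditions for a Steiner system $S(r,k,n)$. If all $r$-sets have the same degree in an $n$-vertex $k$-uniform hypergraph, and this degree is at least $(1-2^{-r}+o(1))\binom{n-r}{k-r}$, then the hypergraph decomposes into such Steiner systems. The constant $1-2^{-r}$ is best possible for all $k>r$. Subject to divisibility, the systems can in turn be resolved into Steiner systems of any prescribed smaller strengths. We also show that minimum codegree $(3/4+o(1))n$ forces a Kirkman triple system, even a transversal one, when $n\equiv3\pmod 6$. This proves the asymptotic forms of two conjectures of Lee.
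\end{abstract}

\section{Introduction}

In Linial's programme of high-dimensional combinatorics~\cite{Linial}, Steiner systems take the place of perfect matchings. Lee~\cite{Lee} asked what becomes of Dirac's theorem under this analogy. He showed that minimum codegree $0.88n$ forces a Steiner triple system in a large $3$-uniform hypergraph of order $n\equiv1,3\pmod6$, and that no constant below $3/4$ does. After an improvement by Zheng~\cite{Zheng}, Delcourt, Lesgourgues and Postle~\cite{DLP} proved that $(3/4+o(1))n$ suffices.

For graphs, much more is true at the same density. Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} proved the $1$-factorization conjecture for large even $n$: every regular graph of degree at least $2\lceil n/4\rceil-1$ is an edge-disjoint union of perfect matchings. We study whether this persists in higher dimensions.

\begin{question}\label{ques}
How dense must a regular hypergraph be to guarantee that its edges can be partitioned into Steiner systems?
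\end{question}

\subsection{Designs and large sets}

An \emph{$(n,k,r,\lambda)$-design} is an $n$-vertex $k$-uniform hypergraph, or \emph{$k$-graph}, in which every $r$-set lies in exactly $\lambda$ edges. Repeated edges are not allowed. When $\lambda=1$ it is a \emph{Steiner system} $S(r,k,n)$. We call $n$ \emph{$(k,r)$-admissible} if $\binom{k-j}{r-j}$ divides $\binom{n-j}{r-j}$ for all $0\le j\le r$. This is necessary for an $S(r,k,n)$ to exist, and Keevash~\cite{K14} showed that it is sufficient for large $n$. Other proofs appear in~\cite{GKLO,DP24,K24}. An edge-disjoint union of Steiner systems is a design, so designs are the regular hypergraphs of Question~\ref{ques}.

For $r=1$, Baranyai~\cite{Bar} decomposed the complete $k$-graph. Cheng, Glock and Lane~\cite{CGL} recently decomposed all large vertex-regular $k$-graphs of admissible order and minimum codegree $(1/2+o(1))n$, as conjectured by Glock, K\"uhn and Osthus~\cite{GKO}. Our concern is with $r\ge2$, where even the complete $k$-graph is difficult. Its decompositions are called \emph{large sets}. They were constructed for triple systems by Lu~\cite{Lu} and Teirlinck~\cite{Tei}, and for all parameters and large $n$ by Keevash~\cite{K18}, whose theorem also covers nearly complete and suitably pseudorandom hosts. As far as we know, no threshold had been determined for any $r\ge2$. We determine all of them asymptotically.

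\begin{theorem}\label{thm:simple}
Let $k>r\ge1$ and $\ve>0$, and let $n$ be sufficiently large and $(k,r)$-admissible. Every $(n,k,r,\lambda)$-design with
\[
\lambda\ge(1-2^{-r}+\ve)\binom{n-r}{k-r}
\]
can be partitioned into $\lambda$ Steiner systems $S(r,k,n)$.
\end{theorem}

Thus, in a codegree-regular $3$-graph, the codegree $(3/4+o(1))n$ that forces one Steiner triple system already forces a decomposition into them.

\subsection{Resolutions and transversals}

A \emph{Kirkman triple system} is a Steiner triple system that can be partitioned into perfect matchings. One exists exactly when $n\equiv3\pmod6$~\cite{RW}. More generally, an \emph{$(r_1,\dots,r_p)$-resolution} of a $k$-graph is a partition into systems $S(r_1,k,n)$, together with a partition of each of these into systems $S(r_2,k,n)$, and so on. Keevash~\cite{K18} constructed such nested partitions of complete $k$-graphs.

A hypergraph with $M$ edges is a \emph{transversal} of $H_1,\dots,H_M$ if its edges can be listed so that the $j$th belongs to $H_j$. Lee~\cite[Conjectures 7.2 and 7.3]{Lee} conjectured that minimum codegree $3n/4+O(1)$ forces a Kirkman triple system, and also a transversal one.

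\subsection{Our results}

Density enters Theorem~\ref{thm:simple} only through the following property.

\begin{definition}
An $n$-vertex $k$-graph $H$ is \emph{$(r,\ve)$-linked} if, for any $r$ disjoint pairs of vertices, there are at least $\ve n^{k-r}$ sets $Z$ of size $k-r$ such that $T\cup Z\in H$ for all $2^r$ sets $T$ consisting of one vertex from each pair.
\end{definition}

\begin{theorem}\label{thm:main}
Let $k>r_1>\dots>r_p\ge1$ and $\ve>0$. Let $n$ be sufficiently large and $(k,r_i)$-admissible for every $i$. Then every $(r_1,\ve)$-linked $(n,k,r_1,\lambda)$-design has an $(r_1,\dots,r_p)$-resolution.
\end{theorem}

Under the hypothesis of Theorem~\ref{thm:simple}, a union bound gives at least $(2^r\ve-o(1))\binom{n-r}{k-r}$ sets $Z$. So that theorem is a consequence of the case $p=1$. Our method also gives the asymptotic forms of Lee's two conjectures, which involve no regularity assumption.

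\begin{theorem}\label{thm:kirkman}
Let $\ve>0$, let $n\equiv3\pmod6$ be sufficiently large, and put $M=n(n-1)/6$. If $H_1,\dots,H_M$ are $3$-graphs on the same $n$ vertices, each of minimum codegree at least $(3/4+\ve)n$, then they have a transversal that is a Kirkman triple system.
\end{theorem}

The constant $1-2^{-r}$ comes from a parity obstruction, which for $(k,r)=(3,2)$ is Lee's. For a map $\chi:[n]\to\mathbb F_2^r$, let $H_\chi$ consist of the $k$-sets $K$ with $\sum_{v\in K}\chi(v)\ne(1,\dots,1)$.

\begin{proposition}\label{prop:parity}
For every large $(k,r)$-admissible $n$ there is a map $\chi$, with all fibres of size $2^{-r}n+O(1)$, such that $H_\chi$ contains no $S(r,k,n)$.
\end{proposition}

\begin{proof}
Put $\lambda_j=\binom{n-j}{r-j}/\binom{k-j}{r-j}$. Modulo $2$, the number of edges of a Steiner system $\mathcal S$ outside $H_\chi$ is
\[
\sum_{K\in\mathcal S}\prod_{i=1}^r\sum_{v\in K}\chi_i(v)=\sum_{v_1,\dots,v_r}\lambda_{|\{v_1,\dots,v_r\}|}\prod_{i=1}^r\chi_i(v_i),
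\]
which does not depend on $\mathcal S$. Start with fibres of nearly equal size, and treat $\chi_1(1),\dots,\chi_r(r)$ as variables. The right side is a multilinear polynomial in which their product has coefficient $\lambda_r=1$. Some choice of these $r$ values therefore makes it odd.
\end{proof}

This example can be made exactly regular, so Theorem~\ref{thm:simple} is sharp. For $k=2$ the sharpness is classical.

\begin{theorem}\label{thm:sharp}
Let $k>r\ge1$, $k\ge3$ and $\ve>0$. For every sufficiently large $(k,r)$-admissible $n$ there is an $(n,k,r,\lambda)$-design with $\lambda\ge(1-2^{-r}-\ve)\binom{n-r}{k-r}$ that contains no $S(r,k,n)$.
\end{theorem}

\paragraph{Proof sketch.}
We label each edge with the systems to which it will belong. A resolution then becomes a partition of a set of \emph{cells} into \emph{blocks}. The outline is that of refined absorption, due to Delcourt and Postle~\cite{DP24}. We reserve a random set of cells, build an \emph{omni-absorber} that handles every possible remainder in it, restore regularity as in~\cite{GKLO}, and apply the nibble. The omni-absorber of~\cite{DP24} is for unlabelled cliques in nearly complete hosts, and two new ingredients are needed here.

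The first is an absorber inside the host. At our density, $2^r+1$ links may have empty intersection, so general configurations cannot be embedded greedily. We build absorbers using only common links of octahedra and duplication of vertices. Multiplicities are removed by splitting and elimination, as in~\cite{K14,K24}, but separately in many complete partite pieces, which are joined by octahedra.

The second is a sparse generating family for the possible remainders. We move the remainder into a blow-up of a sparse pattern of bounded size. There we cancel its degrees at the empty set, then at single vertices, and so on. At each stage the degrees lie in a finitely generated abelian group that does not depend on $n$, so corrections of bounded size suffice. Reduction modulo a constant, as in~\cite{K24}, and Montgomery's robust bipartite graphs~\cite{Mon} then bound the coefficients.

\paragraph{Organization.}
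Section~\ref{sec:prelim} sets up the problem and collects tools. Section~\ref{sec:abs} constructs absorbers for bounded sets, and Section~\ref{sec:omni} constructs the omni-absorber. Section~\ref{sec:frac} supplies fractional decompositions. The theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:concl} discusses what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}

We work in the following setting. Fix $\ve>0$ and integers $k\ge r_0>r_1>\dots>r_p\ge1$. If $r_0=k$, we require $p\ge1$ and put $r=r_1$. Otherwise we put $r=r_0$. There are disjoint \emph{classes} $V_0,\dots,V_p$ of vertices, with
\[
|V_0|=n,\qquad \ve n^{r_{i-1}-r_i}\le|V_i|\le n^{r_{i-1}-r_i}\quad(1\le i\le p).
\]
Vertices of $V_0$ are \emph{points}, and the others are \emph{labels}. Implicit constants depend only on $k$, $\ve$ and any displayed subscript. Constants in a hierarchy are chosen from right to left and may depend on $k$.

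A \emph{block} consists of $k$ points and one label from each of $V_1,\dots,V_p$. A \emph{cell of level $i$} consists of $r_i$ points and one label from each of $V_1,\dots,V_i$. No cell contains another. A cell is \emph{small} if it has at most $r$ points. Thus all cells are small, except for those of level $0$ when $r_0=k$. A \emph{face} is a subset of a cell, and it is \emph{proper} if it is not a cell.

A \emph{vector} is a finite formal integer combination of sets, and a family is identified with the sum of its members. Families may have repeated members. The product of disjoint sets is their union, and we extend this bilinearly. The \emph{boundary} $\partial B$ of a block is the sum of the cells it contains.

Let $H$ be an $(r,\ve)$-linked $k$-graph on $V_0$. An \emph{$H$-block} is a block whose points form an edge of $H$. Let $G$ consist of all small cells, together with the edges of $H$ if $r_0=k$. A set of cells is \emph{decomposable} if it can be partitioned into boundaries of $H$-blocks. Our aim is to decompose $G$.

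Let $\vol(S)$ be the product, over $v\in S$, of the size of the class of $v$. Put $\nu=n^{r_0}$ and $\Delta=\vol(B)/\nu$, where $B$ is a block. Cells have volume $\Theta(\nu)$ and proper faces have volume $O(\nu/n)$. Each cell lies in $O(\Delta)$ blocks, two distinct cells lie in $O(\Delta/n)$ common blocks, and each cell of $G$ lies in $\Omega(\Delta)$ $H$-blocks.

\subsection{Octahedra and divisibility}

Suppose the classes are divided into linearly ordered \emph{parts}. Unless we say otherwise, the parts are the classes themselves. The \emph{type} of a set lists the sizes of its intersections with the parts. For a vector $L$, let $d_L(S)$ be the sum of $L(x)$ over all $x\supseteq S$, and let $d_L(S;\tau)$ be the same sum restricted to sets $x$ of type $\tau$.

A \emph{$j$-octahedron} is a product $b=\prod_{i=1}^j(u_i-v_i)$, where the $2j$ vertices are distinct and $u_i,v_i$ lie in the same part. The $2^j$ sets in its support are its \emph{transversals}, and its type is their common type. For $j=0$ it is the empty set with coefficient $1$. It is \emph{short} if each $u_i$ is at distance less than $2k$ from $v_i$ in the order. If $Y$ is a vector on sets disjoint from the vertex set $V(b)$, then
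\begin{equation}\label{eq:oct}
d_{bY}(S;\tau)=
\begin{cases}
b(T)\,d_{TY}(S;\tau)&\text{if $T=S\cap V(b)$ is a transversal,}\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Indeed, no term contains a whole pair, and the terms cancel if $S$ misses a pair.

A vector $f$ on the $j$-sets of one type is \emph{null} if $d_f(S)=0$ whenever $|S|<j$. We often use the following consequence of double counting: if $d_L(S;\tau)=0$ whenever $|S|<j$, then $S\mapsto d_L(S;\tau)$ is null on the $j$-sets of each type.

\begin{lemma}\label{lem:null}
Suppose that every part has at least $2k$ vertices. A null vector, of a type whose entries are at most $k$, is an integer combination of short octahedra of that type.
\end{lemma}

\begin{proof}
For one part and arbitrary octahedra, this is a theorem of Graver and Jurkat~\cite{GJ}. For several parts, the group of vectors of a given type is a tensor product with one factor for each part. In each factor the null vectors are the kernel of a map to a free group, and hence a direct summand. A null vector is killed by each of these maps, so it lies in the tensor product of the kernels. This is generated by octahedra. Finally, shorten the pairs one at a time, by telescoping $u_i-v_i$ through all intermediate vertices that lie in no other pair.
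\end{proof}

For a vector $L$ on cells, let $\mathbf d_L(S)=(d_L(S;i))_{i=0}^p$ list its degrees by level. For a face $S$, put $\mathbf g_S=\mathbf d_{\partial B}(S)$, where $B$ is any block containing $S$. If $S$ has $s$ points, the $i$th entry is $\binom{k-s}{r_i-s}$ when $S$ lies in a cell of level $i$, and zero otherwise. We call $L$ \emph{divisible} if $\mathbf d_L(S)\in\mathbb Z\mathbf g_S$ for every face $S$. Boundaries are divisible. Also, if the transversals of an octahedron $b$ are cells and $Z$ completes them to blocks, then \eqref{eq:oct} gives
\begin{equation}\label{eq:celloct}
\partial(bZ)=b,
\end{equation}
because no cell contains another.

\begin{lemma}\label{lem:integral}
If $W$ has at least $3k$ vertices in each class, then every divisible vector supported inside $W$ is the boundary of an integer combination of blocks inside $W$.
\end{lemma}

\begin{proof}
Suppose that $L$ is divisible and $\mathbf d_L(S)=0$ whenever $|S|<j$. On the faces of one type and of size $j$, write $\mathbf d_L(S)=f(S)\mathbf g_S$. Then $f$ is null, so it is an integer combination of octahedra $b$ inside $W$. Complete each to a vector $bZ$ on blocks inside $W$, and subtract the corresponding combination of the $\partial(bZ)$. By \eqref{eq:oct}, this cancels $f$ and changes no other degree at a set of size at most $j$. Treating all types for $j=0,1,\dots$ reduces $L$ to zero.
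\end{proof}

For $0\le i<p$, a \emph{joint of level $i$} consists of $r_{i+1}$ points and one label from each of $V_1,\dots,V_i$. For such a joint $y$, put
\[
\kappa_y(L)=d_L(y;i)-\beta_i\,d_L(y;i+1),\qquad \beta_i=\binom{k-r_{i+1}}{r_i-r_{i+1}}.
\]
Write $\kappa=(\kappa_y)_y$ and $N=k!$.

\begin{lemma}\label{lem:kappa}
If $L$ is divisible, then $\kappa(L)=0$. If $\kappa(L)=0$, then $NL$ is divisible.
\end{lemma}

\begin{proof}
The entries of $\mathbf g_y$ at levels $i$ and $i+1$ are $\beta_i$ and $1$, which gives the first statement. For the second, note that the levels of the cells containing a face $S$ form an interval. If $i$ and $i+1$ belong to it, summing $\kappa_y(L)=0$ over the joints $y\supseteq S$ of level $i$ shows that $d_L(S;i+1)$ is a fixed multiple of $d_L(S;i)$. The same relation holds for $\mathbf g_S$, so $\mathbf d_L(S)\in\mathbb Q\mathbf g_S$. Every nonzero entry of $\mathbf g_S$ divides $N$.
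\end{proof}

Apply the last two lemmas with $p=0$ and $r_0=j<k$. For every $j$-set $S$ we obtain a vector on $k$-sets, of bounded size, whose degree is $N$ at $S$ and zero at every other $j$-set. We call it a \emph{decoder} for $S$.

\subsection{Sparse embeddings}

A family of sets is \emph{$\theta$-sparse} if every proper face $S$ lies in at most $\theta\nu/\vol(S)$ members. Suppose that $F$ is a $\theta$-sparse set of cells. If all but one of the vertices of a cell are fixed, only an $O(\theta)$ fraction of the choices for the last vertex give a cell of $F$. In particular,
\begin{equation}\label{eq:avoid}
\text{each cell $x$ lies in $O(\theta\Delta)$ blocks that contain a cell of $F\setminus\{x\}$.}
\end{equation}

We will describe configurations using \emph{formal} vertices, each with a specified class, and then map these to real vertices. A \emph{plan of width $h$} is a family of sets of real and formal vertices, called \emph{bags}, together with a partition of the formal vertices into \emph{groups}. Bags and groups have size at most $h$, and each group meets at most $h$ bags. Sparseness of a plan refers to the real faces in its bags. A \emph{placement} of a group is a class-preserving map from it to the real vertices.

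\begin{lemma}\label{lem:embed}
For all $h$ and $\xi>0$ there is $C=C(h,\xi,k,\ve)$ such that the following holds for fixed $\theta>0$ and large $n$. The groups of a $\theta$-sparse plan of width $h$ are to be placed in a given order. Suppose that, as long as the map is injective on every bag, at least a $\xi$ fraction of the placements of the next group are permitted. Then there are permitted placements that are injective on every bag and make the family of bags $C\theta$-sparse.

If $\theta\le C^{-2}$ and $F$ is a $C^{-1}$-sparse set of cells, we can also ensure that distinct cells contained in bags have distinct images, and that those with a formal vertex are mapped outside $F$.
\end{lemma}

\begin{proof}
Choose rapidly increasing constants $1=a_0,a_1,\dots,a_{k+p},C$. A proper face $S$ is \emph{full} if it currently lies in at least $a_{|S|}\theta\nu/\vol(S)$ bags. We never put a full face into a further bag. A step affects at most $h$ bags, and $\nu/\vol(S)=\Omega(n)$, so $S$ always lies in at most $2a_{|S|}\theta\nu/\vol(S)$ bags. By double counting, a given face of size $j-1$ is extended to a full face by at most a $2ha_{j-1}/a_j$ fraction of any class. A step puts at most $h2^h$ faces into bags, and each contains a vertex of the current group. So our rule excludes at most a $\xi/4$ fraction of the placements.

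We also give different images to any two vertices that lie in bags meeting a common group. This excludes an $O_h(1/n)$ fraction, and proves the first statement. It also separates any two cells whose images are completed at the same step.

For the second statement, the cells completed at earlier steps, the real cells in bags and the cells of $F$ together form an $O_h(1/C)$-sparse set. Avoiding it excludes at most a further $\xi/4$ fraction.
\end{proof}

\subsection{Matching tools}

\begin{lemma}\label{lem:template}
For every $a\ge1$ there is a bipartite graph with $O(a)$ vertices and maximum degree $O(1)$, with $a$ distinguished vertices on each side, such that deleting equally many distinguished vertices from the two sides always leaves a graph with a perfect matching.
\end{lemma}

\begin{proof}
For bounded $a$ take $K_{a,a}$. For large $a$, Montgomery~\cite[Lemma 2.8]{Mon} constructed a bipartite graph of maximum degree at most $40$ with sides $X$ and $Y\cup Z$, where $|X|=3a$ and $|Y|=|Z|=2a$, in which $X$ can be matched to the union of $Y$ and any $a$ vertices of $Z$. Distinguish half of $Z$, and attach a distinguished pendant vertex to each vertex of the other half. After the deletion, match the remaining pendant vertices. Exactly $a$ vertices of $Z$ are left.
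\end{proof}

We use the nibble with reserves of Delcourt and Postle~\cite{DP22}, as stated in~\cite[Section 2]{DP24}.

\begin{theorem}\label{thm:nibble}
For every $q\ge2$ and $\beta\in(0,1)$ there is $\alpha>0$ such that the following holds for large $D$. Let $\calG_1\cup\calG_2$ be a $q$-graph on a disjoint union $U\cup R$, in which any two vertices lie in at most $D^{1-\beta}$ edges. Suppose that $\calG_1$ lies inside $U$ and has all degrees between $D-D^{1-\beta}$ and $D$. Suppose that each edge of $\calG_2$ has exactly one vertex in $U$, and that its degrees are at least $D^{1-\alpha}$ on $U$ and at most $D$ on $R$. Then there is a matching covering $U$.
\end{theorem}

\begin{lemma}\label{lem:nibble}
Fix $q\ge2$ and $C\ge1$, let $n$ be large, and let $n/C\le d\le n^C$. Let $\calG$ be a $q$-graph on a disjoint union $U\cup R$ of size at most $n^C$, with degrees at most $Cd$ and pair degrees at most $Cd/n$. Suppose that $\calG[U]$ has a perfect fractional matching $w\le C/d$, and that every vertex of $U$ lies in at least $d/C$ edges whose other vertices are in $R$. Then $\calG$ has a matching covering $U$.
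\end{lemma}

\begin{proof}
Independently keep each edge $e\subseteq U$ with probability $dw(e)/C$, and each edge with exactly one vertex in $U$ with probability $1/\log n$. By Chernoff's bound, Theorem~\ref{thm:nibble} applies with $D=d/C+d^{2/3}$ and $\beta=1/(4C)$.
\end{proof}

The last tool is the colour absorber of Montgomery, M\"uyesser and Pehova.

\begin{lemma}[{\cite[Lemma 3.3]{MMP}}]\label{lem:colour}
Let $\alpha\in(0,1)$. Consider a bipartite graph with sides $E$ and $I$, where $8|E|\le\alpha^2|I|$ and every vertex of $E$ has degree at least $\alpha|I|$. For every integer $1\le\ell\le\alpha^7|E|/10^5$ there are disjoint $I_0,I_1\subseteq I$, with $|I_0|=|E|-\ell$ and $|I_1|\ge\alpha^7|I|/10^5$, such that $E$ can be perfectly matched to the union of $I_0$ and any $\ell$ vertices of $I_1$.
\end{lemma}

\section{Cubes and exclusive absorbers}\label{sec:abs}

The configurations in this section are abstract, so new vertices of every class are always available.

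\subsection{Removing multiplicities}

We use the iterated doubling construction familiar from hypergraph quasirandomness (see~\cite{CHPS}) in the role of Keevash's clique exchange~\cite{K24}. Let $B$ be a block and $\calE$ its set of cells, and put $\calE_v=\{x\in\calE:v\notin x\}$. The \emph{cube} consists of the blocks
\[
B_\omega=\{(v,\omega|_{\calE_v}):v\in B\},\qquad\omega\in\{0,1\}^{\calE},
\]
where a copy of $v$ has the class of $v$. Two blocks $B_\omega,B_{\omega'}$ share their copy of $v$ exactly when $v$ belongs to every cell at which $\omega$ and $\omega'$ differ. Hence distinct blocks meet in a face. They share a cell exactly when they differ in a single coordinate $x$, and then they meet in their copy of $x$. So each cell of a block of the cube lies in exactly two of its blocks, and
\begin{equation}\label{eq:cube}
\sum_\omega(-1)^{|\omega|}\partial B_\omega=0.
\end{equation}
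Write $B_0$ and $B_x$ for the blocks given by the zero vector and the unit vector at $x$. A copy of a vertex outside $x$ records $\omega_x$. Thus every block of the cube meets $B_0\cup B_x$ in a subset of $B_0$ or in a subset of $B_x$.

To \emph{split} a signed block, identify it with $B_0$ in a cube whose other vertices are new, and use \eqref{eq:cube} to replace it by the other blocks. A family $\Psi$ of signed blocks is \emph{clean over} a vertex set $U$ if:
\begin{enumerate}
\item[(C1)] each cell $x\subseteq U$ lies in exactly $|\partial\Psi(x)|$ members, and every other cell lies in no member or in exactly two, of opposite signs;
\item[(C2)] each member meets $U$ in a face, and any two members meet in a face.
\end{enumerate}

\begin{lemma}\label{lem:clean}
For every family $\Phi$ of signed blocks inside $U$ there is a family $\Psi$, clean over $U$, with $\partial\Psi=\partial\Phi$. If all members of $\Phi$ are transversals of $k+p$ disjoint sets, each within a class, then the same holds for $\Psi$ after new vertices are added to these sets. Both statements remain true if only small cells are counted as cells.
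\end{lemma}

\begin{proof}
Split every member of $\Phi$. Now each member contains at most one cell inside $U$, two members containing the same such cell meet exactly in it, and (C1) holds for the cells not inside $U$.

Suppose that $x\subseteq U$ lies in members $B^+,B^-$ of opposite signs. Identify them with $B_0,B_x$ in a cube whose other vertices are new, and use \eqref{eq:cube} to replace them by the other blocks. The number of members containing $x$ drops by two. Every other cell of $B^+$ or $B^-$ passes to one new block, of the same sign. Every further cell of a new block has a new vertex and lies in two members. No new block contains a cell inside $U$, so we can repeat this until (C1) holds.

Splitting every member once more preserves (C1) and gives (C2). For the second statement, make all identifications respect the given sets, and put each copy of a vertex in the set containing that vertex. The argument is unchanged if $\calE$ consists of the small cells.
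\end{proof}

\subsection{Absorbers in linked hypergraphs}

A \emph{gadget} is a $k$-graph obtained from a set of \emph{roots}, with no edges, by finitely many of the following operations.
\begin{enumerate}
\item[(G1)] Add an isolated vertex, or delete an edge.
\item[(G2)] Choose $j$ disjoint pairs of vertices, where $0\le j\le r$. Add a set $Z$ of $k-j$ new vertices, and the edges $T\cup Z$ for all transversals $T$ of the pairs.
\item[(G3)] Add a new vertex with the same link as some non-root vertex.
\end{enumerate}
Attaching a gadget to another one along the roots of the former again gives a gadget.

\begin{lemma}\label{lem:gadget}
For every gadget there is $\xi>0$, depending only on the gadget and $\ve$, with the following property for large $n$. For every injection of the roots into $V_0$, at least a $\xi$ fraction of its extensions are embeddings into $H$.
\end{lemma}

\begin{proof}
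Only an $O(1/n)$ fraction of the extensions are not injective. Operation (G1) is harmless. For (G2), add $r-j$ arbitrary pairs, apply linkedness, and put one vertex of each added pair into $Z$. This gives $\Omega(n^{k-j})$ choices. For (G3), the Cauchy--Schwarz inequality turns a fraction $\xi$ into a fraction of at least $\xi^2-o(1)$.
\end{proof}

\begin{lemma}\label{lem:lattice}
For every $k$-set $K$ there is a vector $\Phi$ on the edges of a gadget rooted at $K$ such that $d_\Phi(S)=d_K(S)$ whenever $|S|\le r$. It is a sum of terms $\pm bZ$, each created by {\rm(G2)}, in which every pair of the octahedron $b$ contains a non-root vertex.
\end{lemma}

\begin{proof}
Start with $\Phi=0$, and suppose that the degrees agree at all sets of size less than $j\le r$. The degrees of $K-\Phi$ at $j$-sets form a null vector, which is a signed sum of $j$-octahedra. Expand each factor as $u-v=(u-w)-(v-w)$, with $w$ new. For each resulting term $\pm b$, apply (G2) and add $\pm bZ$ to $\Phi$. By \eqref{eq:oct}, the degrees now agree up to size $j$.
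\end{proof}

In the next lemma and its proof, only small cells are counted as cells. We write $\partial'$ for the corresponding boundary.

\begin{lemma}\label{lem:simulate}
For every block $B$ there is a family $\Psi$ of signed blocks, clean over $B$, such that $\partial'\Psi=\partial'B$ and the point sets of its members form a gadget rooted at the points of $B$.
\end{lemma}

\begin{proof}
We enlarge the gadget as we go. A \emph{box} is a collection of $k+p$ disjoint sets, each within a class, whose transversals are blocks with point sets in the gadget, and in which each set of points contains a non-root vertex. We may add new vertices to any set of a box. For points this is (G3), and for labels there is nothing to check. We first write $\partial'B$ as a sum of \emph{pieces}, each the boundary of a combination of blocks in one box, so that no cell occurs too often.

Apply Lemma~\ref{lem:lattice} to the points of $B$, and add the labels of $B$ to every edge. This gives $\partial'B=\sum_Qs_Q\partial'Q$, where $s_Q=\pm1$ and each block $Q$ lies in a box. Pair the positive and negative occurrences of each cell, leaving just one positive occurrence of each cell of $B$ unpaired. For every paired occurrence $x\subseteq Q$, put $O_{Q,x}=\prod_{v\in x}(v-v')$. Here $v'$ is a new vertex, used only for this occurrence, added to the set containing $v$ in the box of $Q$. By \eqref{eq:celloct}, the vector
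\[
D_Q=\partial'Q-\sum_{x\text{ paired}}O_{Q,x}
\]
is a boundary in this box. The vectors $s_QD_Q$ are our first pieces.

The rest of $\partial'B$ is a sum of differences $O_{Q,x}-O_{Q',x}$, one for each pair of occurrences. Write such a difference as
\begin{equation}\label{eq:hinge}
\prod_i(v_i-v_i')-\prod_i(v_i-v_i'')=\sum_l\Bigl(\prod_{i<l}(v_i-v_i'')\Bigr)(v_l''-v_l')\Bigl(\prod_{i>l}(v_i-v_i')\Bigr).
\end{equation}
Each summand is an octahedron with at most $r$ pairs of points, and each pair contains a non-root vertex. Apply (G2) to its pairs of points, and add any missing labels. By \eqref{eq:celloct}, the summand is then a boundary in a box. These summands are the remaining pieces.

All pieces have entries in $\{0,\pm1\}$. Among cells without primed vertices, those of $B$ occur in one piece and the others in none. Consider a cell with a primed vertex that occurs in some piece. If it has vertices of both kinds $v_i'$ and $v_i''$, it occurs in exactly two summands of \eqref{eq:hinge}, indexed by its last $v_i''$ and its first $v_i'$. If it has only one kind, it occurs in one summand and in one of $D_Q,D_{Q'}$. The two signs are opposite, since the total is zero.

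Let $U$ be the set of all vertices used so far. Apply Lemma~\ref{lem:clean} to each piece, within its box and over $U$, with different new vertices for different pieces. The union $\Psi$ of the resulting families satisfies (C1) over $B$ by the preceding paragraph. Every member meets $U$ in a face, and members from different pieces meet inside $U$. So (C2) holds too.
\end{proof}

\begin{lemma}\label{lem:absorber}
Let $L$ be a divisible set of cells inside a finite set $U$. There are families $\Psi^+,\Psi^-$, each consisting of blocks with disjoint boundaries, such that $\partial\Psi^+=\partial\Psi^-+L$ and no cell of $\partial\Psi^-$ lies inside $U$. The point sets of their blocks, except those that are cells of $L$, form a gadget rooted at the points of $U$.
\end{lemma}

\begin{proof}
Enlarge $U$ if necessary, treating the added points as non-roots. Lemmas~\ref{lem:integral} and~\ref{lem:clean} give a family $\Psi$, clean over $U$, with boundary $L$. Its positive and negative parts have all the required properties except the last.

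If $r_0<k$, replace each member by its own copy of the family in Lemma~\ref{lem:simulate}, with the appropriate sign. This preserves (C1), and the resulting point sets form a gadget.

If $r_0=k$, keep the members whose point sets are cells of $L$. By (C1), the others form pairs of opposite signs with a common point set. By (C2), the two members of a pair share no label. Replace them by two oppositely signed copies of the family in Lemma~\ref{lem:simulate}, using the same new points and different new labels. Every small cell has a label, so the two copies share no small cell. Within one copy, (C2) shows that the point sets are distinct and that each has a new point. Each of them therefore occurs exactly once with each sign. So the boundary and (C1) are preserved at all levels.
\end{proof}

\section{Sparse generators and the omni-absorber}\label{sec:omni}

\subsection{Sparse generators}

The blocks in the next two lemmas need not be $H$-blocks. In both proofs, we pad each bag with its own group of formal vertices so that it has at least $3k$ vertices in each class. Then Lemma~\ref{lem:integral} applies inside it.

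\begin{lemma}\label{lem:generate}
Let $1/n\ll\theta\ll\gamma\ll\ve$. For every $\theta$-sparse set $X$ of cells there is a $\gamma$-sparse family of blocks such that every divisible vector supported on $X$ is an integer combination of their boundaries.
\end{lemma}

\begin{proof}
Choose $\theta\ll1/m\ll\rho\ll\gamma$. Divide each class into $m$ ordered parts of nearly equal size. Types and short octahedra refer to these parts.

\emph{Moving to a pattern.} Put each type of cell into a set $P$ independently with probability $\rho$, and let $X_P$ be the set of cells with types in $P$. We can choose $P$ with the following properties.
\begin{enumerate}
\item[(P1)] The set $X_P$ is $O(\rho)$-sparse.
\item[(P2)] For every cell $x$, one can prescribe parts for new vertices $v'$ in the classes of the vertices $v\in x$, so that every term of $O_x=\prod_{v\in x}(v-v')$ other than $x$ lies in $X_P$.
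\end{enumerate}
For (P1) it is enough that, once the parts of all but one vertex of a cell are fixed, at most $2\rho m$ choices for the last part give a type in $P$. For (P2), there are $\Omega(m)$ disjoint choices of distinct parts not met by $x$, and they succeed independently with probability $\Omega_\rho(1)$. So there are $m^{O(1)}$ conditions, each failing with probability $e^{-\Omega_\rho(m)}$.

Use Lemma~\ref{lem:embed} to place such an $O_x$ for every $x\in X$, in an $O_m(\theta)$-sparse family of bags. Each $O_x$ is divisible by \eqref{eq:celloct}. If $L$ is supported on $X$, then $L-\sum_xL(x)O_x$ is supported on $X_P$. It remains to generate the divisible vectors supported on $X_P$.

\emph{Choosing generators.} Let $\sigma$ be the type of a proper face $T$. For this paragraph, make all parts infinite. Consider the vectors $TY$ that are supported on cells containing $T$ with types in $P$, and that satisfy $\mathbf d_{TY}(S)\in\mathbb Z\mathbf g_S$ for every face $S\supseteq T$. Their degree lists $(d_{TY}(T;\tau))_{\tau\in P}$ form a subgroup $\Gamma_\sigma$ of $\mathbb Z^P$. Fix $Y_{\sigma,1},\dots,Y_{\sigma,t}$ whose lists form a basis of $\Gamma_\sigma$. These choices do not involve $n$, so their number and sizes are $O_m(1)$.

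Our generators are of two kinds. The first are the short octahedra with types in $P$. The second are the products $bY_{\sigma,a}$, one for every short octahedron $b$ of a proper face type $\sigma$ and every $a$. Each product uses its own type-preserving copy of $Y_{\sigma,a}$, disjoint from $b$, which is placed below. All generators are supported on $X_P$, and they are divisible by \eqref{eq:oct} and \eqref{eq:celloct}.

We claim that, however the copies are placed, these generate every divisible $L$ supported on $X_P$. Suppose that $d_L(S;\tau)=0$ for all $\tau$ and all $|S|<j$, and let $\sigma$ be the type of a face of size $j$. If $\sigma$ is a type of cell, then the restriction of $L$ to it is null, and Lemma~\ref{lem:null} lets us cancel it by generators of the first kind. Otherwise, let $S$ have type $\sigma$. Restricting $L$ to the cells containing $S$ shows that $(d_L(S;\tau))_{\tau\in P}\in\Gamma_\sigma$. Let $f_1(S),\dots,f_t(S)$ be its coordinates in our basis. Each function $d_L(\,\cdot\,;\tau)$ is null on the sets of type $\sigma$, so by linear independence each $f_a$ is null. Write $f_a=\sum_b\alpha_{a,b}b$ with short octahedra $b$, and subtract $\sum_{a,b}\alpha_{a,b}\,bY_{\sigma,a}$ from $L$. In both cases, \eqref{eq:oct} shows that we cancel the degrees at sets of type $\sigma$ and change no other degree at a set of size at most $j$. Induction on $j$ proves the claim.

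\emph{Placing the generators.} Consider a generator $bY$ with $b=\prod_i(u_i-v_i)$, where $Y$ is the empty set for the first kind. Introduce a formal vertex $w_i$ in the class of each $u_i$, and write
\[
bY=\sum_{T=\{t_1,\dots,t_j\}}b(T)\Bigl(\prod_i(t_i-w_i)\Bigr)Y,
\]
where $t_i\in\{u_i,v_i\}$. Divisibility depends only on the classes, so each summand is divisible. Give each summand a bag consisting of $T$, the $w_i$ and the vertices of $Y$. The $w_i$ and the vertices of $Y$ form one group, and the vertices of $Y$ must be placed in their prescribed parts.

The real part of this bag is $T$, and each set is a transversal of $O(1)$ short octahedra. For the first kind we therefore have an $O(\rho)$-sparse plan of width $O(1)$, with all placements permitted. For the second kind we have an $O_m(1/n)$-sparse plan of width $O_m(1)$, because $T$ is a proper face, and an $\Omega_m(1)$ fraction of the placements are permitted. Apply Lemma~\ref{lem:embed} to the two plans separately.

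Finally take all blocks inside all our bags. This family is $(O(\rho)+O_m(\theta))$-sparse, and Lemma~\ref{lem:integral} shows that it has the required property.
\end{proof}

\begin{lemma}\label{lem:bounded}
Let $1/n\ll\theta\ll\gamma\ll\ve$. For every $\theta$-sparse set $X$ of cells there is a $\gamma$-sparse family $\calQ$ of signed blocks such that every divisible set $L\subseteq X$ is the boundary of a subfamily of $\calQ$.
\end{lemma}

\begin{proof}
Choose $\theta\ll\gamma_0\ll\gamma$, and let $\calQ_0$ be a $\gamma_0$-sparse family from Lemma~\ref{lem:generate}. Put $X'=X+\partial\calQ_0$, an $O(\gamma_0)$-sparse multiset of cells. Reducing coefficients modulo $N^3$, we can write each divisible $L\subseteq X$ as
\[
L=\partial\Phi+N^3L',\qquad |L'(x)|\le X'(x)\ \text{ for all }x,\qquad\kappa(L')=0,
\]
where $\Phi$ uses each member of $\calQ_0$ between $0$ and $N^3-1$ times. We put $N^3-1$ copies of $\calQ_0$ into $\calQ$. It remains to express $N^3L'$.

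Let $y$ be a joint of level $i$. Take a decoder for its points, and extend its edges to blocks using the labels of $y$ and new labels. Keep only the cells of level at most $i$ in the boundary, and multiply by $N/\beta_i$. The result $t$ satisfies $\kappa_y(t)=N^2$, and $\kappa_{y'}(t)=0$ for all other joints $y'$. A \emph{token at $y$} is a copy of $t$ whose vertices outside $y$ form a new group of formal vertices.

For each occurrence of a cell $x$ in $X'$ and each sign $s$, form the vector
\[
u=sN\Bigl(N^2x-\sum_{y\subseteq x}\kappa_y(x)\,t_y\Bigr),
\]
where $\kappa_y(x)t_y$ stands for a signed sum of $|\kappa_y(x)|$ new tokens at $y$. Give these tokens the sign of $s\kappa_y(x)$. By Lemma~\ref{lem:kappa}, $u$ is divisible. At each joint we have created equally many positive and negative tokens. Make them the distinguished vertices on the two sides of a graph from Lemma~\ref{lem:template}, and create a token for each remaining vertex. For each edge $tt'$, form the divisible vectors $\pm N(t-t')$.

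Given $L'$, select for each $x$ exactly $|L'(x)|$ of its vectors $u$, with $s$ the sign of $L'(x)$. Subtracting them from $N^3L'$ leaves $N$ times the signed sum of their tokens. As $\kappa_y(L')=0$, equally many positive and negative tokens are selected at each joint $y$. Take a perfect matching of the selected and the undistinguished tokens at $y$, and another of the undistinguished tokens alone. The difference of the two matchings expresses the contribution of $y$ as a sum of distinct vectors $\pm N(t-t')$ from our list.

Give each listed vector a bag, consisting of its cell $x$ or joint $y$ and the groups of its tokens. Each token is used $O(1)$ times, and there are $O(\sum_{x\supseteq y}X'(x))$ tokens at $y$. So this is an $O(\gamma_0)$-sparse plan of width $O(1)$, which we place by Lemma~\ref{lem:embed}. The listed vectors have boundedly many isomorphism types. By Lemma~\ref{lem:integral}, each is the boundary of $O(1)$ signed blocks in its bag. Add these blocks to $\calQ$.
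\end{proof}

\subsection{The omni-absorber}

We now replace signed blocks by disjoint sets of cells, adapting the fake edges of~\cite{DP24}. A \emph{negative copy} of a cell $x$ is the set $\partial B-x$, where $B$ is a block consisting of $x$ and new vertices. A \emph{positive copy} of $x$ is obtained from a negative copy by replacing each of its cells with a negative copy of that cell. Modulo divisible vectors, these sets equal $-x$ and $x$ respectively. All their cells contain new vertices. Any cell in them that is not small was formed by adding new points to at most $r$ earlier points. By (G1) and (G2), such cells form a gadget rooted at the points of $x$. Hence an $\Omega(1)$ fraction of the placements of a copy lie in $G$, whether or not $x\in G$.

\begin{lemma}\label{lem:omni}
Let $1/n\ll\theta\ll\gamma\ll\mu\ll\ve$. Let $F$ be a $\mu$-sparse set of cells and let $R\subseteq G\setminus F$ be $\theta$-sparse. There is a $\gamma$-sparse set $A$, with $R\subseteq A\subseteq G\setminus F$, such that $A\setminus L$ is decomposable for every divisible $L\subseteq R$.
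\end{lemma}

\begin{proof}
Use Lemma~\ref{lem:embed} to add disjoint negative copies of all cells of $R$. This gives a divisible $O(\theta)$-sparse set $X$ with $R\subseteq X\subseteq G\setminus F$. It suffices to find a $\gamma/2$-sparse set $A_0\subseteq G\setminus(F\cup X)$ such that $A_0\cup L$ is decomposable for every divisible $L\subseteq X$, since then $A=A_0\cup X$ works.

Choose $\theta\ll\gamma_0\ll\gamma$, and take a $\gamma_0$-sparse family $\calQ$ for $X$ from Lemma~\ref{lem:bounded}. For each signed block in $\calQ$, create a copy of each of its cells, with the sign of the block. Call the union of these copies a \emph{bundle}. For each cell $x$ in $X$ or in a block of $\calQ$, add copies until it has the same number $a_x$ of each sign. Take a graph from Lemma~\ref{lem:template} with $a_x+1$ distinguished vertices on each side. On one side these represent the positive copies and $x$ itself. On the other they represent the negative copies and a dummy. Create a copy of the appropriate sign for each undistinguished vertex. Delete the dummy, and delete $x$ if $x\notin X$. For each remaining edge, call the union of its two ends a bundle too. Every bundle is divisible.

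Let $L\subseteq X$ be divisible, say $L=\partial\calQ'$ with $\calQ'\subseteq\calQ$. Select the bundles of the members of $\calQ'$. If they use $a^+$ positive and $a^-$ negative copies of $x$, then $L(x)=a^+-a^-$. Counting $x$ only when it belongs to $L$, the numbers of distinguished vertices left on the two sides are $a_x-a^++L(x)$ and $a_x-a^-$. These are equal, so there is a perfect matching. Thus the union of $L$ and all the copies can be partitioned into bundles.

Attach to each bundle its own absorber $(\Psi^+,\Psi^-)$ from Lemma~\ref{lem:absorber}. Let $A_0$ consist of all the copies and all the sets $\partial\Psi^-$. Using $\Psi^+$ for the selected bundles and $\Psi^-$ for the others partitions $A_0\cup L$ into boundaries of blocks.

It remains to place the new vertices. Those of each copy form a group, as do those of each absorber, and the copies are placed first. Take a bag for each cell of $X$, for each copy, and for each bundle together with its absorber. The real part of a bag lies in the cell or block from which it arose. There are $O(a_x+1)$ copies of $x$, each in $O(1)$ bundles, and the bundles have boundedly many isomorphism types. So the plan is $O(\gamma_0)$-sparse and has width $O(1)$. Permit the placements that embed the relevant gadgets into $H$. By Lemmas~\ref{lem:gadget} and~\ref{lem:embed}, we can map the cells of $A_0$ to distinct cells of $G\setminus(F\cup X)$ so that $A_0$ is $O(\gamma_0)$-sparse and all blocks of the absorbers are $H$-blocks.
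\end{proof}

\section{Fractional decompositions}\label{sec:frac}

Call $H$ \emph{balanced} if there is a real weighting $w$ of the $H$-blocks with $\partial w=G$ and $\ve\le\Delta w\le1/\ve$ everywhere. The next lemma is a regularity boost in the manner of~\cite{GKLO}, carried out one level at a time.

\begin{lemma}\label{lem:boost}
Let $1/n\ll\mu\ll\ve$. Suppose that $H$ is balanced and that $A\subseteq G$ is divisible and $\mu$-sparse. Then the $H$-blocks containing no cell of $A$ have nonnegative weights of size $O(1/\Delta)$ with boundary $G\setminus A$.
\end{lemma}

\begin{proof}
Restrict $w$ to these blocks, and let $\delta=(G\setminus A)-\partial w$ be the error. It is supported on $G\setminus A$, its entries are $O(\mu)$ by \eqref{eq:avoid}, and $\kappa(\delta)=0$. For $i=0,\dots,p$ in turn, we cancel the error at level $i$ without changing it at earlier levels. Each step will change each weight by $O(\mu/\Delta)$. So these three properties of $\delta$ persist, and the weights stay positive.

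Let $x\in G\setminus A$ have level $i$. If $x$ is small, take a decoder for its points, replace each of its edges using Lemma~\ref{lem:lattice}, and divide by $N$. If $x$ is not small, take the single edge $x$. Extend the edges to blocks using the labels of $x$ and new labels. This gives a real combination $\Phi_x$ of boundedly many blocks whose boundary at level $i$ is exactly $x$. We use the same pattern for all cells of level $i$. Every cell other than $x$ in these blocks has a new vertex. By Lemma~\ref{lem:gadget}, an $\Omega(1)$ fraction of the placements are injective and give $H$-blocks, while only an $O(\mu)$ fraction give a cell of $A$. Call a placement \emph{valid} if it is injective, gives $H$-blocks and avoids $A$.

For $i=0$, let $\psi_x$ be the average of $\Phi_x$ over the valid placements, and add $\sum_x\delta(x)\psi_x$ to $w$.

For $i\ge1$ and a joint $y$ of level $i-1$, let $G_y$ be the set of cells of level $i$ in $G\setminus A$ that contain $y$. Since $\kappa_y(\delta)=0$ and $\delta$ vanishes at level $i-1$, we have $\sum_{x\in G_y}\delta(x)=0$. For $x,x'\in G_y$, the combinations $\Phi_x$ and $\Phi_{x'}$ differ only in their label from $V_i$, and an $\Omega(1)$ fraction of the placements are valid for both. Let $\psi_{x,x'}$ be the average of $\Phi_x$ over these. Add
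\[
\sum_y\frac1{|G_y|}\sum_{x,x'\in G_y}\bigl(\delta(x)-\delta(x')\bigr)\psi_{x,x'}
\]
to $w$. The boundaries of $\psi_{x,x'}$ and $\psi_{x',x}$ agree at levels less than $i$, so nothing changes there. At a cell $x$ of level $i$, the boundary increases by exactly $\delta(x)$.

Finally, fix a block $B$. A block of $\Phi_x$ that meets $x$ in $T$ can be mapped to $B$ only if $T\subseteq B$. In each of our averages this happens with probability $O(\vol(T)/\vol(B))$. Each $T\subseteq B$ lies in $O(\nu/\vol(T))$ cells $x$. So the weight of $B$ changes by $O(\mu\nu/\vol(B))=O(\mu/\Delta)$.
\end{proof}

For Theorem~\ref{thm:kirkman} we also need the following. It is the case $(d_1,d_2)=(0.005,0.26)$ of the main theorem of Delcourt, Lesgourgues and Postle.

\begin{theorem}[\cite{DLP}]\label{thm:DLP}
Let $J$ be a graph of large order $n$ and minimum degree at least $0.995n$. Let $\mathcal T$ be a set of its triangles such that each edge of $J$ lies in at most $0.26n$ triangles outside $\mathcal T$. Then $J$ has a fractional decomposition into triangles of $\mathcal T$.
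\end{theorem}

\begin{lemma}\label{lem:triples}
Every $3$-graph $H$ of large order $n$ and minimum codegree at least $3n/4$ has edge weights between $1/(800n)$ and $101/n$ such that every pair receives total weight $1$.
\end{lemma}

\begin{proof}
Partition $H$ greedily into $800n$ partial Steiner triple systems of maximum degree at most $n/500$. This is possible because a triple is excluded from at most $3n$ systems by its pairs, and from at most $751n$ by its vertices.

Fix one system and let $J$ be the graph of uncovered pairs. By Theorem~\ref{thm:DLP}, $J$ has a fractional decomposition into edges of $H$. Choose one whose largest weight $t$ is as small as possible. We bound $t$ by deleting heavy triples, as in~\cite{Lee}. If $t>100/n$, each pair lies in fewer than $n/100$ triples of weight $t$. Theorem~\ref{thm:DLP} then gives a decomposition avoiding these triples, and mixing in a little of it lowers $t$. Hence $t\le100/n$. Give the triples of the fixed system weight $1$, and average over all $800n$ systems.
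\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{lemma}\label{lem:reserve}
Let $1/n\ll\sigma\ll\mu\ll\ve$, and let $F$ be a $\mu$-sparse set of cells. Put each cell of $G\setminus F$ into $R$ independently with probability $\sigma$. With probability $1-e^{-\Omega_\sigma(n)}$, the set $R$ is $O(\sigma)$-sparse, and every cell of $G$ lies in $\Omega_\sigma(\Delta)$ $H$-blocks whose other cells belong to $R$.
\end{lemma}

\begin{proof}
Sparseness follows from Chernoff's bound. For a fixed cell $x$, the expected number of the required blocks is $\Omega_\sigma(\Delta)$ by \eqref{eq:avoid}. Order the vertices, and group the other cells by their last vertex outside $x$. The group of a vertex of $V_i$ affects $O(\Delta/|V_i|)$ blocks through $x$. The squares of these bounds sum to $O(\Delta^2/n)$, so McDiarmid's inequality and a union bound finish the proof.
\end{proof}

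\subsection{Resolutions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\ve$ is small. Let $H$ be the given design, and take $r_0=k$ and
\[
|V_1|=\lambda,\qquad |V_{i+1}|=\binom{n-r_{i+1}}{r_i-r_{i+1}}\Big/\binom{k-r_{i+1}}{r_i-r_{i+1}}\quad(1\le i<p).
\]
These are integers by admissibility, and they have the required sizes because $\lambda\ge\ve n^{k-r_1}$. A decomposition of $G$ gives each edge of $H$ one sequence of labels, and the edges with any prescribed first $i$ labels cover each $r_i$-set exactly once. It is therefore the desired resolution.

By double counting, every $r_i$-set lies in $|V_1|\cdots|V_i|$ edges. Since $\Delta=|V_1|\cdots|V_p|$, the constant weight $1/\Delta$ on the $H$-blocks has boundary $G$. So $H$ is balanced, and $\mathbf d_G(S)=\alpha_S\mathbf g_S$ for some real $\alpha_S$. If $S$ has $s$ points and lies in a cell of level $i\ge1$, then $\alpha_S$ is $\binom{n-s}{r_i-s}/\binom{k-s}{r_i-s}$ times a product of class sizes. Otherwise the only nonzero entry of $\mathbf g_S$ is $1$. In both cases $\alpha_S$ is an integer, so $G$ is divisible.

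Choose $1/n\ll\sigma\ll\gamma\ll\ve$. With $F=\emptyset$, take $R$ from Lemma~\ref{lem:reserve} and a $\gamma$-sparse set $A\supseteq R$ from Lemma~\ref{lem:omni}. The set $A$ is decomposable, and hence divisible. Lemma~\ref{lem:boost} gives a fractional decomposition of $U=G\setminus A$. Apply Lemma~\ref{lem:nibble}, with $d=\Delta$, to the hypergraph on $U\cup R$ whose edges are the boundaries of $H$-blocks. We obtain a decomposition of $U\cup L$ for some $L\subseteq R$. Both $U$ and $U\cup L$ are divisible, so $L$ is divisible. Hence the remaining set $A\setminus L$ is decomposable.
\end{proof}

\subsection{Transversal Kirkman triple systems}

\begin{proof}[Proof of Theorem~\ref{thm:kirkman}]
Assume that $\ve\le1/800$. Take $k=3$, $p=1$, $r_0=2$, $r_1=1$ and $|V_1|=(n-1)/2$. Each block has six cells, $|G|=6M$, and a partition of $G$ into boundaries of blocks is a Kirkman triple system. As in the preceding proof, $G$ is divisible, since $n$ is both $(3,2)$- and $(3,1)$-admissible.

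For nonempty $I\subseteq[M]$, let $H_I$ consist of the triples that lie in $H_j$ for at least $\ve|I|/2$ indices $j\in I$. By double counting, it has minimum codegree at least $(3/4+\ve/2)n$. So all $H_I$ and all $H_j$ are $(2,\ve)$-linked. Dividing the weights of Lemma~\ref{lem:triples} equally among the labels shows that each $H_j$ is balanced.

Choose $1/n\ll\sigma\ll\gamma\ll\eta\ll\mu\ll\ve$. By Lemma~\ref{lem:embed}, with all vertices formal, there is a family $E$ of $\lfloor\eta n^2\rfloor$ $H_{[M]}$-blocks with disjoint boundaries such that $F=\partial E$ is $\mu$-sparse. Join each block of $E$ to the indices $j$ for which it is an $H_j$-block. Lemma~\ref{lem:colour}, with $\alpha=\ve/2$ and $\ell=\lfloor\alpha^7|E|/10^5\rfloor$, gives sets $I_0,I_1$ with $|I_1|\ge2\ell$. Fix $I_2\subseteq I_1$ of size $\ell$.

Take $R\subseteq G\setminus F$ satisfying Lemma~\ref{lem:reserve} for $H_{I_2}$ and for every $H_j$. Take a $\gamma$-sparse set $A$ from Lemma~\ref{lem:omni} for the host $H_{I_2}$. Then $q=|A|/6$ is an integer less than $\ve\ell/2$. Choose $I_3$ with $I_2\subseteq I_3\subseteq I_1$ and $|I_3|=\ell+q$, and put
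\[
G'=G\setminus(F\cup A),\qquad J=[M]\setminus(I_0\cup I_3).
\]
Then $|J|=M-|E|-q=|G'|/6$.

Consider the $7$-graph on $(G'\cup J)\cup(R\cup I_2)$ whose edges are the sets $\partial B\cup\{j\}$ with $B$ an $H_j$-block. Its degrees are $O(n^4)$ and its pair degrees are $O(n^3)$. For each $j\in J$, Lemma~\ref{lem:boost} gives a fractional decomposition $w_j$ of $G'$ into $H_j$-blocks, necessarily of total weight $|J|$. The weights $w_j(B)/|J|=O(n^{-4})$ therefore form a perfect fractional matching on $G'\cup J$. Each cell of $G'$ lies in $\Omega_\sigma(n^2)$ $H_{I_2}$-blocks whose other cells are in $R$, and each of these admits at least $\ve\ell/2$ indices from $I_2$. For each $j\in J$, there are $\Omega_\sigma(n^4)$ $H_j$-blocks with all cells in $R$. So Lemma~\ref{lem:nibble}, with $d=n^4$, gives a matching that covers $G'\cup J$.

Suppose that it uses $s$ indices of $I_2$. Then the set $L$ of cells of $R$ that it covers is divisible and has size $6s$. Decompose $A\setminus L$ into $q-s$ $H_{I_2}$-blocks. Since $q<\ve\ell/2$, we can greedily assign to them distinct suitable unused indices from $I_2$. Exactly $\ell$ indices of $I_3$ remain, and Lemma~\ref{lem:colour} matches these and $I_0$ to $E$. Every cell and every index has now been used exactly once.
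\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume that $\ve<1/2$. We find a design inside the hypergraph $H_\chi$ of Proposition~\ref{prop:parity}. There are no labels, and the parts are the fibres of $\chi$. Boundaries and cubes are defined with the $r$-sets as cells. Sparseness and Lemma~\ref{lem:embed}, which do not involve blocks, are used with the $k$-sets as cells. Let $\Lambda$ be the group generated by the boundaries of the edges of $H_\chi$.

First we show that, if $W$ has $3k$ points in each part, then the boundaries of the edges of $H_\chi[W]$ span all rational vectors on the $r$-subsets of $W$. Suppose that $f(K)=\sum_{e\subseteq K,\,|e|=r}g(e)$ vanishes on $H_\chi[W]$, and let $K\subseteq W$ be a non-edge. Choose $r+1$ points of $K$ and distinct replacements for them in $W\setminus K$. The alternating sum of $f$ over all $2^{r+1}$ ways of making replacements is zero. We can prescribe the change in $\chi$ caused by each replacement. Let $u_1,\dots,u_r$ be a basis of $\mathbb F_2^r$. The changes $0,u_1,\dots,u_r$ produce just two non-edges, with opposite signs, and this shows that $f(K)$ depends only on the type of $K$. The changes $u_1,u_1,u_2,\dots,u_r$ produce two non-edges with equal signs. So shifting the values of $\chi$ at two points of $K$ by $u_1$ negates $f$. Doing this for each of the three pairs in a triple restores the type of $K$, and hence $f(K)=-f(K)$. Thus $f=0$, and the existence of decoders gives $g=0$, as required. Consequently there is a constant $N'$ such that, for each $r$-set $e\subseteq W$, the vector $N'e$ is the boundary of $O(1)$ signed edges of $H_\chi[W]$.

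Next we find sparse generators for $\Lambda$. For each type $\tau$ of edge of $H_\chi$, and each short $j$-octahedron $b$ with $j\le r$ whose transversals extend to type $\tau$, choose one set $Z$ such that $bZ$ has type $\tau$. Cancelling degrees for $j=0,\dots,r$, as in Lemma~\ref{lem:integral}, shows that the vectors $\partial(bZ)$ generate $\Lambda$. By Lemma~\ref{lem:embed}, with a bag $T\cup Z$ for each transversal $T$, we can choose the sets $Z$ so that the edges involved form an $o(1)$-sparse family.

Let $Q$ contain each edge of $H_\chi$ independently with probability $1-\ve$, and let $\lambda$ be a multiple of $N'$ nearest to $(1-\ve)(1-2^{-r})\binom{n-r}{k-r}$. Consider splitting a signed edge of $H_\chi$. Call a placement of its cube \emph{permitted} if each copy of a vertex stays in the part of that vertex, the new positive edges lie outside $Q$, and the new negative edges lie in $Q$. All these sets have the type of the original edge, so they belong to $H_\chi$. By the inequalities used in Lemma~\ref{lem:reserve}, we may fix $Q$ so that every $r$-set has degree $\lambda+o(n^{k-r})$ and, for every signed edge, an $\Omega(1)$ fraction of the placements are permitted.

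The error $\lambda\mathbf 1-\partial Q$ belongs to $\Lambda$. Express it in our generators and reduce the coefficients modulo $N'$. What remains is $N'$ times a vector with entries $o(n^{k-r})$. Express each of its terms $\pm N'e$ inside a separate set $W$, placed by Lemma~\ref{lem:embed}. The error is now the boundary of an $o(1)$-sparse family of signed edges of $H_\chi$. Split them all, and use Lemma~\ref{lem:embed} to choose permitted placements in which all new edges are distinct. Adding the positive edges to $Q$ and deleting the negative ones gives an $(n,k,r,\lambda)$-design inside $H_\chi$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

Our thresholds are asymptotic. In particular, Theorem~\ref{thm:kirkman} does not give the additive constant in Lee's conjectures. Removing the error term would require an analysis of hosts that are not linked, such as those close to $H_\chi$. We expect that an additive constant is also enough for decompositions.

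\begin{conjecture}
There is a constant $C$ such that every $(n,3,2,\lambda)$-design with $n\equiv1,3\pmod6$ and $\lambda\ge3n/4+C$ can be partitioned into Steiner triple systems, and into Kirkman triple systems if $n\equiv3\pmod6$.
\end{conjecture}

Theorem~\ref{thm:main} places no lower bound on the density of a linked design beyond its being a positive constant. It would be interesting to describe all dense designs that have no decomposition into Steiner systems, and to decide whether each must be close to a hypergraph with a divisibility obstruction.

\end{document}
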